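\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Lm}{\Lambda_{\wh{\fm}}}
\newcommand{\Gs}{\mathcal{G}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}

\title{Profinite Rigidity of Affine Groups over Noetherian Domains}
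\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be any domain which is generated as a ring by a finitely generated group of units $Q$. We determine the profinite genus of $\Lambda^m\rtimes Q$ among all finitely generated residually finite groups. In particular, $\Lambda\rtimes Q$ is profinitely rigid in the absolute sense if and only if $\Pic(\Lambda)=0$. The solvable Baumslag--Solitar groups arise from $\Lambda=\Z[1/n]$; new rigid examples include Baumslag's metabelian group and the wreath products $F\wr\Z^d$ for all finitely generated abelian $F$. The main tool is an untwisting theorem for ideals in abelian group rings, which also shows that finite presentability is a profinite invariant of metabelian groups. The criterion fails for rings which are not domains: we find a finitely presented metabelian group of Hirsch length four with infinite genus. Thus the theorem of Grunewald, Pickel and Segal does not extend to solvable groups of finite rank.
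\end{abstract}
\maketitle

\section{Introduction}
How much of a group of affine transformations do its finite quotients remember? The \emph{profinite genus} $\Gs(\Gamma)$ of a finitely generated residually finite group $\Gamma$ is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with $\wh\Delta\cong\wh\Gamma$. If it has one element, $\Gamma$ is \emph{profinitely rigid in the absolute sense}. Wykowski \cite{Wyk} proved that the solvable Baumslag--Solitar groups $\operatorname{BS}(1,n)$ have this property. Among metabelian groups it is also known for free metabelian groups \cite{FreeMetab}, for $(\Z/p)^m\wr\Z$ \cite{Blachar} and for $\Z^m\wr\Z$ \cite{NW}. Each of these results concerns one particular kind of coefficient ring. In this article, we treat all domains at once, in every dimension and characteristic.

\begin{definition}
A \emph{marked domain} is a pair $(\Lambda,Q)$, where $\Lambda$ is a domain and $Q\le\Lambda^\times$ is a finitely generated subgroup which generates $\Lambda$ as a ring. An isomorphism of marked domains is a ring isomorphism matching the two subgroups.
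\end{definition}

Every finitely generated subgroup $Q$ of the multiplicative group of a field gives a marked domain $(\Z[Q],Q)$, where $\Z[Q]$ is the subring generated by $Q$. We reserve the notation $\Z Q$ for the group ring. Let $\mathcal P_m(\Lambda)$ be the set of isomorphism classes of finitely generated projective $\Lambda$-modules of rank $m$. The group $\Aut(\Lambda,Q)$ acts on it by twisting.

\begin{restatable}{theoremA}{thmA}\label{Thm::Genus}
Let $(\Lambda,Q)$ be a marked domain and $m\ge1$. The assignment $P\mapsto P\rtimes Q$ induces a bijection
\[
\mathcal P_m(\Lambda)/\Aut(\Lambda,Q)\longrightarrow\Gs(\Lambda^m\rtimes Q).
\]
Hence $\Lambda^m\rtimes Q$ is profinitely rigid in the absolute sense if and only if every projective $\Lambda$-module of rank $m$ is free. For $m=1$, the condition is $\Pic(\Lambda)=0$.
\end{restatable}

For $|n|\ge2$, the group $\operatorname{BS}(1,n)$ is the case $(\Z[1/n],\langle n\rangle)$ with $m=1$; the other three values of $n$ give $\Z$, $\Z^2$ and the Klein bottle group. The use of projective modules to \emph{construct} groups in a genus goes back to Pickel \cite{Pickel}, and genera of torus bundle groups were studied in \cite{Nery}. The content of Theorem~\ref{Thm::Genus} is that the genus contains nothing else. Together with its proof, it supplies many rigid groups, including both families of lamplighter groups above.

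\begin{restatable}{theoremA}{thmB}\label{Thm::Examples}
The following groups are profinitely rigid in the absolute sense.
\begin{enumerate}
\item $\Z[Q]^m\rtimes Q$, for every finitely generated $Q\le\Q^\times$ and every $m\ge1$.
\item $\Lambda\rtimes Q$, for every marked unique factorisation domain $(\Lambda,Q)$. This includes Baumslag's finitely presented group $\Z[x^{\pm1},(1+x)^{-1}]\rtimes\langle x,1+x\rangle$ from \cite{Baumslag}.
\item $F\wr\Z^d$, for every finitely generated abelian group $F$ and every $d\ge1$.
\end{enumerate}
\end{restatable}

As in \cite{Wyk}, the strategy is to pass from groups to modules over a group ring $\Z A$, with $A$ abelian. The difficulty is that an isomorphism of profinite completions matches the modules only up to a twist by an automorphism of $\wh A$. In \cite{Wyk} the twist is an element of $\wh\Z^\times$, and it is handled by the solution of the support problem \cite{CS}. In general it is a matrix in $\operatorname{GL}_d(\wh\Z)$. We identify exactly the part of the group on which it must be integral.

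\begin{definition}
Let $(\Lambda,Q)$ be a marked domain with fraction field $K$. Its \emph{constant field} $k$ is the algebraic closure of the prime field in $K$. A \emph{circuit} is a minimal $k$-linearly dependent subset of $Q$. The \emph{core} $Q^\circ$ consists of the elements of $Q$ having a non-zero power in the subgroup generated by all circuits that contain $1$.
\end{definition}

For example, $Q^\circ=Q$ for subrings of number fields and for Baumslag's group, while $(\Z[x^{\pm1}],\langle x\rangle)$ has trivial core. Given a prime ideal $\fp\trianglelefteq\Z A$, write $\Lambda(\fp)=\Z A/\fp$ and let $Q(\fp)$ be the image of $A$ in this domain. An isomorphism $\alpha\colon\wh A\to\wh B$ extends to an isomorphism $\wh{\Z A}\to\wh{\Z B}$ of profinite rings, also denoted $\alpha$. A bar denotes closure in a profinite completion.

\begin{restatable}{theoremA}{thmC}\label{Thm::Untwist}
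Let $A,B$ be finitely generated abelian groups, let $I\trianglelefteq\Z A$ and $J\trianglelefteq\Z B$ be ideals, and let $\alpha\colon\wh A\to\wh B$ be an isomorphism with $\alpha(\ol I)=\ol J$. There is a bijection $\fp\mapsto\fq$ from the primes minimal over $I$ to the primes minimal over $J$ such that:
\begin{enumerate}
\item $\alpha(\ol\fp)=\ol\fq$, and $\alpha$ descends to an isomorphism $\wh{Q(\fp)}\to\wh{Q(\fq)}$;
\item the latter restricts to an isomorphism of discrete groups $Q(\fp)^\circ\to Q(\fq)^\circ$, which extends to an isomorphism of marked domains $(\Lambda(\fp),Q(\fp))\to(\Lambda(\fq),Q(\fq))$.
\end{enumerate}
\end{restatable}

For principal ideals in one variable, results of this kind were obtained by Ueki \cite{Ueki} and, in the form closest to ours, by Hanany \cite{Hanany}; see also \cite{Suciu} for related work on cohomology jump loci. Our proof adapts three known techniques: the Kummer-theoretic method of \cite{Chevalley,Schinzel,CS}, the use of $p$-th powers for unit equations in characteristic $p$ \cite{Voloch,Sun}, and the differential algebra of Ax and Rosenlicht \cite{Ax,Rosenlicht}. Section~\ref{Sec::Generic} combines them in a single field, and Section~\ref{Sec::Untwist} deduces Theorem~\ref{Thm::Untwist}.

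Since Theorem~\ref{Thm::Untwist} has no hypotheses on the ideals, it applies to every finitely generated metabelian group. Finite presentability is not a profinite invariant in general \cite{Lubotzky}, but we obtain the following.

\begin{restatable}{theoremA}{thmD}\label{Thm::FP}
Let $\Gamma$ be a finitely generated metabelian group and $\Delta\in\Gs(\Gamma)$. Some isomorphism $H^1(\Delta,\Q)\to H^1(\Gamma,\Q)$, extended to real coefficients, identifies the Bieri--Strebel invariants of the two groups. In particular, $\Delta$ is finitely presented if and only if $\Gamma$ is.
\end{restatable}

One would like to remove the word ``domain'' from Theorem~\ref{Thm::Genus}. Failing that, one might hope that finitely generated residually finite solvable groups of finite Pr\"ufer rank, the natural class containing $\operatorname{BS}(1,n)$, at least have finite genus, as polycyclic groups do \cite{GPS}. Both statements are false.

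\begin{restatable}{theoremA}{thmE}\label{Thm::Infinite}
Let $\Lambda=\Z[\frac12][\varepsilon]/(\varepsilon^2)$ and $Q_j=\langle 2(1+\varepsilon),\,1+2^j\varepsilon\rangle\le\Lambda^\times$ for $j\ge0$. Each $Q_j$ generates $\Lambda$ as a ring, and $\Pic(\Lambda)=0$. The groups $\Gamma_j=\Lambda\rtimes Q_j$ are torsion-free, finitely presented and metabelian, of finite Pr\"ufer rank and Hirsch length four. They are pairwise non-isomorphic and have isomorphic profinite completions.
\end{restatable}

Infinite genera of metabelian groups appear already in \cite{Pickel}, but we know of no earlier example of finite rank. The results on groups are proved in Section~\ref{Sec::Groups}. There we also treat non-split extensions and ascending HNN-extensions of $\Z^n$, and we count the genus of every non-abelian finitely generated subgroup of $\Q\rtimes\Q^\times$. Our methods do not reach the non-solvable Baumslag--Solitar groups.

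\section{General Theory}\label{Sec::Gen}

\subsection{Foundational results}
All rings are commutative. Let $\Lambda$ be a finitely generated ring and $M$ a finitely generated $\Lambda$-module. Maximal ideals of $\Lambda$ have finite index, and the profinite completion of $M$ decomposes into adic completions as
\begin{equation}\label{Eq::Product}
\wh M\cong\prod_{\fm\in\operatorname{Max}(\Lambda)}M_{\wh\fm}\cong M\otimes_\Lambda\wh\Lambda;
\end{equation}
compare \cite[Section 2]{Wyk}. Consequently, completion is exact on finitely generated modules and $M\to\wh M$ is injective. For an ideal $I$, we have $\ol I=I\wh\Lambda$ and $\ol I\cap\Lambda=I$.

Finitely generated rings are excellent \cite[7.8.3]{EGA}. We use three consequences.
\begin{itemize}
\item[(E1)] If $\Lambda$ is a domain, then $\Lambda[1/h]$ is regular for some $h\neq0$.
\item[(E2)] If $\Lambda$ is reduced, then so is $\wh\Lambda$.
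\item[(E3)] If $\Lambda$ and $\Lm$ are domains with fraction fields $K$ and $L$, then $L/K$ is separable. In characteristic $p$, this says that $K$ and $L^q$ are linearly disjoint over $K^q$ for every power $q$ of $p$.
\end{itemize}

\begin{lemma}\label{Lem::Basic}
Let $\Lambda$ be a finitely generated ring, $I$ an ideal and $M$ a finitely generated module.
\begin{enumerate}
\item The annihilator of $\wh M$ in $\wh\Lambda$ is $\ol{\Ann_\Lambda(M)}$.
\item The radical of $\ol I$ is the closure of the radical of $I$.
\item $\wh M\cong\wh\Lambda^m$ if and only if $M$ is projective of constant rank $m$.
\item If $\Lambda=\Z Q$ with $Q$ finitely generated abelian, then $H^2(Q,M)\to H^2(Q,\wh M)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), complete the exact sequence $0\to\Ann_\Lambda(M)\to\Lambda\to M^n$ defined by a set of $n$ generators. For (2), the ideal $\sqrt I\,\wh\Lambda$ is nilpotent modulo $\ol I$, and it is radical by (E2). For (3), which is essentially in \cite{Wyk}, use \eqref{Eq::Product} and the fact that $M_{\wh\fm}$ is free of rank $m$ if and only if the localisation $M_\fm$ is. For (4), compute cohomology from a resolution of $\Z$ by finitely generated free $\Z Q$-modules. By exactness, $H^2(Q,\wh M)$ is the completion of the finitely generated module $H^2(Q,M)$.
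\end{proof}

We shall also use the following facts about a finitely generated abelian group $G$. Every subgroup $H\le G$ satisfies $\wh H\le\wh G$ and $\wh H\cap G=H$. The quotient $\wh G/G$ is torsion-free. Finally, $\wh G/\wh G^n=G/G^n$ for all $n\geq1$.

\subsection{The core of a marked domain}
For a marked domain $(\Lambda,Q)$, write $\Lambda^\circ=\Z[Q^\circ]$.

\begin{lemma}\label{Lem::Core}
There are $x_1,\dots,x_s\in Q$ such that $Q=Q^\circ\times\langle x_1,\dots,x_s\rangle$ and $\Lambda$ is the Laurent polynomial ring $\Lambda^\circ[x_1^{\pm1},\dots,x_s^{\pm1}]$. In particular, the kernel of $\Z Q\to\Lambda$ is generated by its intersection with $\Z Q^\circ$, and the constant field $k$ lies in the fraction field of $\Lambda^\circ$.
\end{lemma}

\begin{proof}
The group $Q/Q^\circ$ is torsion-free by definition, so we may lift a basis to $x_1,\dots,x_s$. Translates of circuits are circuits, so every circuit lies in one coset of $Q^\circ$. By induction on the size of its support, every $k$-linear relation among elements of $Q$ is a sum of relations supported on circuits. Hence the part of a relation supported on any one coset is again a relation. Thus the $x_i$ are algebraically independent over $\Lambda^\circ$, and the remaining assertions follow.
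\end{proof}

It follows that every automorphism of $\wh Q$ fixing $Q^\circ$ pointwise preserves the closure of $\operatorname{Ker}(\Z Q\to\Lambda)$. So the core cannot be replaced by a larger subgroup in Theorem~\ref{Thm::Untwist}.

\section{Generic Completions}\label{Sec::Generic}
In this section, $\Lambda$ is a finitely generated domain with fraction field $K$, and $G\le\Lambda^\times$ is a subgroup. The unit group of such a domain is finitely generated \cite[Chapter 2, \S7]{Lang}, so $G$ is too. For each maximal ideal $\fm$, the inclusion of $G$ extends continuously to a homomorphism $\wh G\to\Lm^\times$. If $\Lambda_\fm$ is regular, then $\Lm$ is a domain, and we write $L_\fm$ for its fraction field.

\subsection{Transcendence}
We use the following form of the Chebotarev density theorem \cite{Serre}. If $R\subseteq R'$ is a finite \'etale Galois extension of infinite finitely generated normal domains with abelian group $H$, then every element of $H$ is the Frobenius element of some maximal ideal of $R$.

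\begin{lemma}\label{Lem::Kummer}
Suppose that $\Lambda$ is regular and $G=\Lambda^\times$. If $v_1,\dots,v_r\in\wh G$ have infinite order, then there is a maximal ideal $\fm$ such that no $v_i$ maps to $1$ in $\Lm$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is normal, $G\cap K^{\times n}=G^n$ for all $n$. For each $i$, choose a prime $\ell_i$ such that the $\ell_i$-component of $v_i$ has infinite order. The order of $v_i$ modulo $\wh G^{\ell_i^e}$ then tends to infinity with $e$.

Suppose first that $\ell_i=p$ is the characteristic of $K$, and that $v_i$ maps to $1$ in some $\Lm$. Given a power $q$ of $p$, write $v_i\in g\wh G^q$ with $g\in G$. Then $g\in K\cap L_\fm^q$, which is $K^q$ by (E3). Hence $g\in G^q$ and $v_i\in\wh G^q$ for all $q$, a contradiction. Such indices $i$ therefore impose no condition on $\fm$. We may assume that $r\ge1$ and that every $\ell_i$ is invertible in $K$.

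Let $w$ be the number of roots of unity in $K$. Choose a power $n$ of $\prod_i\ell_i$ such that every $v_i$ has order greater than $rw$ modulo $\wh G^n$, and write $v_i\in g_i\wh G^n$ with $g_i\in G$. Then $g_i$ has order greater than $rw$ in $K^\times/K^{\times n}$. Put $K_n=K(\mu_n)$. The kernel of
\[
K^\times/K^{\times n}\longrightarrow K_n^\times/K_n^{\times n}
\]
is $H^1(\Gal(K_n/K),\mu_n)$, and we claim that $w$ annihilates it. Indeed, each $\sigma\in\Gal(K_n/K)$ acts on $\mu_n$ by some exponent $c_\sigma$. As $\sigma$ is central, it acts trivially on cohomology, so $c_\sigma-1$ annihilates $H^1$. The greatest common divisor of $n$ and all the $c_\sigma-1$ is $|\mu_n\cap K|$, which divides $w$. This proves the claim.

Thus $g_i$ has order greater than $r$ in $K_n^\times/K_n^{\times n}$. Let $K_n'=K_n(g_1^{1/n},\dots,g_r^{1/n})$ and $H=\Gal(K_n'/K_n)$. By Kummer theory, the stabiliser of each $g_i^{1/n}$ has index greater than $r$ in $H$. These $r$ subgroups cannot cover $H$, so some $\sigma\in H$ moves every $g_i^{1/n}$.

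Let $R\subseteq R'$ be the integral closures of $\Lambda[1/n]$ in $K_n$ and $K_n'$. This extension is \'etale because $n$ and the $g_i$ are units, and $R$ is infinite because $G$ is. Choose a maximal ideal of $R$ with Frobenius element $\sigma$. Its residue field contains $n$ distinct $n$-th roots of unity, so no $g_i$ is an $n$-th power there. Let $\fm$ be its intersection with $\Lambda$. Then no $v_i$ maps to $1$ in $\Lambda/\fm$.
\end{proof}

We now assemble the fields $L_\fm$ into one field, in which $G$ can be recognised inside $\wh G$.

\begin{proposition}\label{Prop::Generic}
Let $X$ be the set of maximal ideals at which $\Lambda$ is regular. There is an ultrafilter $\mathcal U$ on $X$ with the following properties.
\begin{enumerate}
\item For every non-zero $h\in\Lambda$, the set $\{\fm\in X:h\notin\fm\}$ belongs to $\mathcal U$.
\item In the ultraproduct $L=\prod_{\mathcal U}L_\fm$, the image of every $u\in\wh G-G$ is transcendental over $K$.
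\end{enumerate}
In particular, $\wh G$ embeds in $L^\times$.
\end{proposition}

\begin{proof}
It suffices to verify a finite intersection property. Given non-zero $h\in\Lambda$, non-zero polynomials $f_1,\dots,f_r\in\Lambda[t]$ and elements $u_1,\dots,u_r\in\wh G-G$, we must find $\fm\in X$ with $h\notin\fm$ and $f_i(u_i)\ne0$ in $\Lm$ for all $i$.

By (E1), we may assume that $\Lambda[1/h]$ is regular. Again by (E1), there is a regular finitely generated domain $\Lambda_1\supseteq\Lambda[1/h]$ over which every $f_i$ splits into linear factors, and in which their leading coefficients and non-zero roots are units. Put $G_1=\Lambda_1^\times$. If $c$ is a non-zero root of $f_i$, then $u_i/c\in\wh{G_1}$ has infinite order, for otherwise $u_i\in G_1\cap\wh G=G$. Lemma~\ref{Lem::Kummer} gives a maximal ideal $\fm_1$ of $\Lambda_1$ at which none of the finitely many elements $u_i/c$ becomes $1$.

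Let $\fm=\fm_1\cap\Lambda$. This ideal has finite index and omits $h$, so it lies in $X$. The continuous map $\Lm\to(\Lambda_1)_{\wh{\fm_1}}$ sends $f_i(u_i)$ to a product of non-zero elements of a domain. Hence $f_i(u_i)\neq0$ in $\Lm$.
\end{proof}

\subsection{Linear relations}
Fix $\mathcal U$ and $L$ as above, and regard $K$ and $\wh G$ as subsets of $L$. The phrase \emph{almost all} refers to $\mathcal U$.

\begin{proposition}\label{Prop::Relations}
Let $\Lambda_0$ be a finitely generated domain with fraction field $K_0$, and let $k_0$ be the algebraic closure of the prime field in $K_0$. Suppose that, for almost all $\fm$, the topological ring $\Lm$ is identified with the completion of $\Lambda_0$ at some maximal ideal, so that $K_0\subseteq L$. If $a_1,\dots,a_r\in K_0\cap\wh G$ are linearly independent over $k_0$ and
\begin{equation}\label{Eq::Unit}
c_1a_1+\dots+c_ra_r=1\qquad\text{with }c_1,\dots,c_r\in k_0^\times,
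\end{equation}
then $a_1,\dots,a_r\in G$.
\end{proposition}

By Proposition~\ref{Prop::Generic}, it is enough to show that the $a_i$ are algebraic over $K$.

\begin{proof}[Proof in characteristic $p$]
Let $q$ range over the powers of $p$. The dimension of the $K_0^q$-span of the $a_i$ is non-decreasing in $q$. Once it has stabilised, a subset of the $a_i$ which is a basis for one value of $q$ is a basis for all larger values. The coordinates of any remaining $a_i$ would then lie in $\bigcap_qK_0^q=k_0$, which is impossible. So we may fix $q$ such that the $a_i$ are linearly independent over $K_0^q$.

The linear disjointness in (E3) passes to ultraproducts, and it applies to both $K_0$ and $K$. Hence the $a_i$ are linearly independent over $L^q$. Write $a_i=g_iw_i^q$ with $g_i\in G$ and $w_i\in\wh G$. The $g_i$ are also linearly independent over $L^q$. As $k_0$ is perfect, \eqref{Eq::Unit} is a relation
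\[
1=\sum_i(c_iw_i^q)\,g_i
\]
with coefficients in $L^q$. By linear disjointness, $1,g_1,\dots,g_r$ are already dependent over $K^q$. The relation is unique up to scaling, so $c_iw_i^q\in K^q$. Thus $c_ia_i\in K$, and $a_i$ is algebraic over $K$.
\end{proof}

In characteristic zero we need two facts from differential algebra. The \emph{constants} of a family of derivations of a field are their common kernel.
\begin{itemize}
\item[(D1)] If a family of derivations of a field $E'$ preserves a subfield $E$, then $E$ and the constants of $E'$ are linearly disjoint over the constants of $E$.
\item[(D2)] Let $C\subseteq E$ be fields of characteristic zero, let $\gamma_1,\dots,\gamma_n\in C$ be linearly independent over $\Q$, and let $y_1,\dots,y_n\in E^\times$. If $\sum_t\gamma_t\,dy_t/y_t=0$ in the module of differentials $\Omega_{E/C}$, then every $y_t$ is algebraic over $C$.
\end{itemize}
For (D1), take a shortest $E$-linear relation among constants of $E'$ that are independent over the constants of $E$, scale one coefficient to $1$, and differentiate. Fact (D2) is \cite[Proposition 4]{Rosenlicht}; see also \cite{Ax}.

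\begin{proof}[Proof in characteristic zero]
Choose a transcendence basis $z_1,\dots,z_d\in\Lambda$ of $K/\Q$, possibly empty, and let $\partial_j=\partial/\partial z_j$. These derivations preserve $\Lambda[1/h]$ for some $h\neq0$. For almost all $\fm$, they therefore extend continuously to $\Lm$, hence to $L_\fm$ and to $L$. Let $C_\fm\subseteq L_\fm$ and $C=\prod_{\mathcal U}C_\fm\subseteq L$ be their constants. The $c_i$ are algebraic over $\Q$, so they lie in $C$.

\textbf{Step I.} \textit{The $a_i$ are linearly independent over $C$.}

A derivation $D$ of $\Lambda_0$ extends continuously to $\Lm$, and then to $L_\fm$. It agrees with $\sum_jD(z_j)\partial_j$ on the $z_j$, hence on $K$, and hence on $\Lm$ by continuity. So $D$ vanishes on $C_\fm$. Every derivation of $K_0$ has a non-zero multiple preserving $\Lambda_0$, so the constants in $K_0$ of all these $D$ are exactly $k_0$. By (D1), the $a_i$ are linearly independent over $C_\fm$ for almost all $\fm$, and therefore over $C$.

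\textbf{Step II.} \textit{The $a_i$ lie in the compositum $E=KC\subseteq L$.}

Let $g_1,\dots,g_b$ generate $G$, and write $u\in\wh G$ as $\prod_sg_s^{\lambda_s}$ with $\lambda_s\in\wh\Z$. Approximating the exponents by integers gives
\begin{equation}\label{Eq::Log}
\frac{\partial_ju}{u}=\sum_s\lambda_s\frac{\partial_jg_s}{g_s}
\end{equation}
in almost every $\Lm$, and so in $L$. Here $\lambda_s$ acts through the continuous map $\wh\Z\to\Lm$, whose image lies in $C_\fm$. Since the $\partial_j$ preserve $E$, we have $\partial_jv\in Ev$ for every $v\in E^\times\wh G$.

We claim that elements $v_1,\dots,v_n\in E^\times\wh G$ from distinct cosets of $E^\times$ never sum to zero. Take a shortest counterexample, necessarily with $n\ge2$, and scale it so that $v_1=1$. Applying $\partial_j$ gives a shorter sum of the same kind, all of whose terms must vanish. Hence $v_2\in C\subseteq E$, a contradiction.

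Now group the terms of $1-\sum_ic_ia_i=0$ according to their cosets of $E^\times$. By the claim, each group sums to zero. As the $a_i$ are independent over $k_0$, the only group is the one containing $1$.

\textbf{Step III.} \textit{In an algebraic closure $L^{\mathrm a}$ of $L$, we have $a_i=\beta_i\delta_i$ with $\beta_i$ algebraic over $K$ and $\delta_i$ algebraic over $C$.}

The field $E$ is algebraic over $C(z_1,\dots,z_d)$, so the $\partial_j$ form a basis of its $C$-derivations. Thus \eqref{Eq::Log} for $u=a_i$ says that $du/u=\sum_s\lambda_s\,dg_s/g_s$ in $\Omega_{E/C}$. Choose a $\Q$-basis $\gamma_1=1,\gamma_2,\dots$ for the span of $1,\lambda_1,\dots,\lambda_b$ in $C$. Choose an integer $n\ge1$ such that $n\lambda_s=\sum_tn_{st}\gamma_t$ with all $n_{st}\in\Z$. Put
\[
y_1=u^n\prod_sg_s^{-n_{s1}}\qquad\text{and}\qquad y_t=\prod_sg_s^{-n_{st}}\quad(t\ge2).
\]
Then $\sum_t\gamma_t\,dy_t/y_t=0$, so $y_1$ is algebraic over $C$ by (D2). Taking $n$-th roots gives the factorisation.

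\textbf{Conclusion.} The $\partial_j$ extend uniquely to $L^{\mathrm a}$. They vanish on the algebraic closure $C^{\mathrm a}$ of $C$. They preserve the algebraic closure $K^{\mathrm a}$ of $K$, whose constants are the algebraic numbers $\Q^{\mathrm a}$. By Step I and (D1) for $L\subseteq L^{\mathrm a}$, the $a_i$ are linearly independent over $C^{\mathrm a}$, and hence so are the $\beta_i$. On the other hand,
\[
1=\sum_i(c_i\delta_i)\beta_i .
\]
By (D1) for $K^{\mathrm a}\subseteq L^{\mathrm a}$, the elements $1,\beta_1,\dots,\beta_r$ are dependent over $\Q^{\mathrm a}$. Uniqueness of the relation gives $c_i\delta_i\in\Q^{\mathrm a}$. Therefore $a_i=\beta_i\delta_i\in K^{\mathrm a}$.
\end{proof}

\section{Untwisting}\label{Sec::Untwist}
We now apply Proposition~\ref{Prop::Relations} to the circuits of a marked domain.

\thmC*

\begin{proof}[Proof of Theorem~\ref{Thm::Untwist}]
By Lemma~\ref{Lem::Basic}(2), we may assume that $I$ and $J$ are radical. Fix a prime $\fq$ minimal over $J$. Put $\Lambda=\Lambda(\fq)$ and $G=Q(\fq)$, and take $\mathcal U$ and $L$ from Proposition~\ref{Prop::Generic}.

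\textbf{Step I.} \textit{For some prime $\fp$ minimal over $I$, the map $\alpha$ descends to a homomorphism $\wh{Q(\fp)}\to\wh G$ which sends $Q(\fp)^\circ$ into $G$.}

Some element of $\Z B-\fq$ lies in all the other primes minimal over $J$, and inverting it identifies $\Z B/J$ with $\Lambda$. So for almost all $\fm$, the domain $\Lm$ is one of the local factors of $\wh{\Z B/J}$ in \eqref{Eq::Product}. An isomorphism of profinite rings matches local factors. Thus $\alpha$ identifies $\Lm$ with the completion of $\Z A/I$ at a maximal ideal. The corresponding localisation of $\Z A/I$ is then a domain, so it is a localisation of $\Lambda(\fp)$ for a unique prime $\fp$ minimal over $I$. There are finitely many such primes, so a single $\fp$ serves for almost all $\fm$.

Put $\Lambda_0=\Lambda(\fp)$ and $Q=Q(\fp)$. We have embedded $\Lambda_0$ in $L$, in such a way that $a\in A$ and $\alpha(a)\in\wh B$ have the same image. Since $\wh G$ embeds in $L^\times$, the composite $A\to\wh B\to\wh G$ factors through $Q$, and $Q\le\wh G$ inside $L$. In particular, $\alpha$ descends to $\wh Q\to\wh G$.

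A circuit $\{1,a_1,\dots,a_r\}$ of $Q$ satisfies the hypotheses of Proposition~\ref{Prop::Relations}, so it lies in $G$. As $\wh G/G$ is torsion-free, we obtain $Q^\circ\le G$.

\textbf{Step II.} \textit{We have $\alpha(\ol\fp)\subseteq\ol\fq$, and $Q^\circ\to G$ extends to an embedding $\Lambda_0^\circ\to\Lambda$.}

Inside $L$, the inclusion $Q^\circ\le G$ gives $\Lambda_0^\circ\subseteq\Lambda$. This is the second assertion. By Step I, the homomorphism $\Z A\to\wh\Lambda$ induced by $\alpha$ factors through $\Z Q$, and on $\Z Q^\circ$ it is the composite $\Z Q^\circ\to\Lambda_0^\circ\to\Lambda$. By Lemma~\ref{Lem::Core}, it therefore vanishes on the whole kernel of $\Z Q\to\Lambda_0$. Hence $\alpha(\fp)\subseteq\ol\fq$, and we take closures.

\textbf{Conclusion.} Apply Steps I and II to $\alpha^{-1}$ and $\fp$. We obtain a prime $\fq'$ minimal over $J$ with $\ol{\fq'}\subseteq\alpha(\ol\fp)\subseteq\ol\fq$. Then $\fq'\subseteq\fq$, so $\fq'=\fq$ and $\alpha(\ol\fp)=\ol\fq$. Moreover, $\alpha^{-1}$ descends to an inverse of $\wh Q\to\wh G$. The same argument starting from any $\fp$ shows that we have a bijection of minimal primes. This proves (1).

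We now have embeddings $\Lambda_0^\circ\to\Lambda$ and $\Lambda^\circ\to\Lambda_0$. By Lemma~\ref{Lem::Core}, they induce embeddings of each constant field into the other. These fields are finite over the prime field, so both embeddings of constant fields are onto. It follows that $\alpha$ and $\alpha^{-1}$ send circuits containing $1$ to circuits containing $1$. Thus $\alpha$ restricts to an isomorphism $Q^\circ\to G^\circ$, which extends to $\Lambda_0^\circ\cong\Lambda^\circ$. Finally, $Q$ and $G$ have equal rank because $\wh Q\cong\wh G$. So the two Laurent polynomial rings in Lemma~\ref{Lem::Core} have the same number of variables, and matching these variables proves (2).
\end{proof}

\section{Applications to the profinite rigidity of groups}\label{Sec::Groups}
Let $\Gamma$ be a finitely generated extension of an abelian group $Q$ by an abelian group $M$. Then $M$ is a finitely generated $\Z Q$-module, and $\Gamma$ is residually finite \cite{Hall}. Applying the latter fact to $\Gamma/M_0$ for each submodule $M_0$ of finite index, we see that the closure of $M$ in $\wh\Gamma$ is the module completion $\wh M$; compare \cite[Section 5]{Wyk}. So there is an exact sequence
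\[
1\to\wh M\to\wh\Gamma\to\wh Q\to1,
\]
which splits if $\Gamma$ does.

Now let $\Delta\in\Gs(\Gamma)$ and fix an isomorphism $\phi\colon\wh\Gamma\to\wh\Delta$. Then $\Delta$ is metabelian, since it embeds in $\wh\Gamma$. Write $A=\Gamma/\Gamma'$ and $B=\Delta/\Delta'$. The map $\phi$ induces an isomorphism $\alpha\colon\wh A\to\wh B$ and an $\alpha$-semilinear isomorphism $\wh{\Gamma'}\to\wh{\Delta'}$ of module completions. By Lemma~\ref{Lem::Basic}(1),
\begin{equation}\label{Eq::Ann}
\alpha(\ol I)=\ol J,\qquad\text{where }I=\Ann_{\Z A}(\Gamma')\text{ and }J=\Ann_{\Z B}(\Delta').
\end{equation}
Thus Theorem~\ref{Thm::Untwist} applies. Call a prime $\fp\trianglelefteq\Z Q$ \emph{faithful} if $Q$ embeds in $\Z Q/\fp$.

\begin{proposition}\label{Prop::Transfer}
In this setting, suppose that $Q\ne1$ and that some faithful prime $\fp$ is minimal over $\Ann_{\Z Q}(M)$. Let $Q^\circ$ be the core of $(\Z Q/\fp,Q)$. Then $\Delta$ is an extension of $Q$ by a finitely generated $\Z Q$-module $N$ such that:
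\begin{enumerate}
\item $\phi(\wh M)=\wh N$, and the induced automorphism $\tau$ of $\wh Q$ fixes $Q^\circ$ pointwise and satisfies $\tau(\ol\fp)=\ol\fp$;
\item if the extension $\Gamma$ splits, then so does $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $g\ne1$ in $Q$. Then $(g-1)M\le\Gamma'\le M$ and $g-1\notin\fp$, so $\Gamma'$ and $M$ have the same non-zero localisation at $\fp$. Hence $\fp$ contains $\Ann_{\Z Q}(\Gamma')$. It is minimal over this ideal, which contains $\Ann_{\Z Q}(M)$. The preimage of $\fp$ in $\Z A$ is therefore minimal over $I$, and its marked domain is $(\Z Q/\fp,Q)$.

Let $\fq$ be the corresponding prime of $\Z B$. Identify the two marked domains by the isomorphism in Theorem~\ref{Thm::Untwist}(2), and let $N$ be the kernel of $\Delta\to Q(\fq)=Q$. By Theorem~\ref{Thm::Untwist}, the map $\phi$ descends to an automorphism $\tau$ of $\wh Q$ with the stated properties. It carries the kernel $\wh M$ of $\wh\Gamma\to\wh Q$ onto the kernel $\ol N$ of $\wh\Delta\to\wh Q$. So $N$ is abelian, and (1) follows.

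If $\Gamma$ splits, then $\wh\Delta\to\wh Q$ has a section. The preimage of $Q$ in $\wh\Delta$ is thus a split extension of $Q$ by $\wh N$. Its class is the image of the class of $\Delta$ under $H^2(Q,N)\to H^2(Q,\wh N)$. By Lemma~\ref{Lem::Basic}(4), the class of $\Delta$ vanishes.
\end{proof}

\subsection{Affine Groups}
We begin with the main theorem.

\thmA*

\begin{proof}[Proof of Theorem~\ref{Thm::Genus}]
If $Q=1$, then $\Lambda$ is $\Z$ or $\Z/p$, and the statement is the rigidity of finitely generated abelian groups. Assume that $Q\ne1$, and let $\fp=\operatorname{Ker}(\Z Q\to\Lambda)$. If $P\in\mathcal P_m(\Lambda)$, then $\wh P\cong\wh\Lambda^m$ by Lemma~\ref{Lem::Basic}(3), so $P\rtimes Q$ lies in the genus.

Conversely, let $\Delta\in\Gs(\Lambda^m\rtimes Q)$. Proposition~\ref{Prop::Transfer} gives $\Delta=N\rtimes Q$ and a $\tau$-semilinear isomorphism $\wh\Lambda^m\to\wh N$, where $\tau(\ol\fp)=\ol\fp$. So $\tau$ induces a ring automorphism of $\wh\Lambda$, and $\wh N$ is a free $\wh\Lambda$-module of rank $m$. In particular, $\fp$ annihilates $N$, and Lemma~\ref{Lem::Basic}(3) gives $N\in\mathcal P_m(\Lambda)$.

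It remains to decide when $P_1\rtimes Q\cong P_2\rtimes Q$. The commutator subgroup of $P_i\rtimes Q$ is a non-zero submodule of the torsion-free $\Lambda$-module $P_i$, so its centraliser is $P_i$. An isomorphism of the groups therefore induces some $\sigma\in\Aut(Q)$ and a $\sigma$-semilinear isomorphism $P_1\to P_2$. Both modules have annihilator $\fp$ in $\Z Q$, so $\sigma\in\Aut(\Lambda,Q)$. Conversely, such a semilinear isomorphism gives an isomorphism of groups. This establishes the bijection. The criterion for rigidity follows because the free module is fixed by $\Aut(\Lambda,Q)$.
\end{proof}

When the core is all of $Q$, no twist remains. The genus is then a question about modules alone, for arbitrary modules and arbitrary extensions.

\begin{theorem}\label{Thm::Reduction}
Let $\Gamma$ be as in Proposition~\ref{Prop::Transfer}, with class $e\in H^2(Q,M)$, and suppose that $Q^\circ=Q$. Then $\Gs(\Gamma)$ consists of the extensions of $Q$ by finitely generated modules $N$, with class $e'\in H^2(Q,N)$, for which some isomorphism of profinite $\Z Q$-modules $\wh M\to\wh N$ carries the image of $e$ to the image of $e'$.
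\end{theorem}

\begin{proof}
If $\Delta\in\Gs(\Gamma)$, then $\tau$ is the identity in Proposition~\ref{Prop::Transfer}. So $\phi$ restricts to an isomorphism between the preimages of $Q$ in $\wh\Gamma$ and $\wh\Delta$. These are the extensions of $Q$ by $\wh M$ and $\wh N$ defined by $e$ and $e'$, and the condition follows.

Conversely, the condition gives $\Gamma/\fa M\cong\Delta/\fa N$ for every ideal $\fa\trianglelefteq\Z Q$ of finite index. Each finite quotient of $\Gamma$ or $\Delta$ factors through one of these groups. Thus $\Gamma$ and $\Delta$ have the same finite quotients, and $\wh\Gamma\cong\wh\Delta$ by \cite{DFPR}.
\end{proof}

For instance, let $\Gamma=M\rtimes\langle t\rangle$ be the ascending HNN-extension of $\Z^n$ along a non-singular integer matrix with an eigenvalue $\lambda$ that is not a root of unity. The kernel of $t\mapsto\lambda$ is a faithful minimal prime of $M$, and the core is $\langle t\rangle$. Hence $\Gs(\Gamma)$ consists exactly of the groups $N\rtimes\langle t\rangle$ with $N$ finitely generated and $\wh N\cong\wh M$ as $\Z[t^{\pm1}]$-modules. For subgroups of the affine group of $\Q$, the genus can be counted.

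\begin{corollary}\label{Cor::Rational}
Let $\Gamma\le\Q\rtimes\Q^\times$ be finitely generated and non-abelian, with translation subgroup $M$ and quotient $Q\le\Q^\times$. Write $\Z[Q]=\Z[1/n]$, and let $f$ be the order of the class $e\in H^2(Q,M)$ of $\Gamma$. Then $f$ is finite and coprime to $n$, and $\Gs(\Gamma)$ is in bijection with
\[
(\Z/f)^\times\big/\langle-1,\ p: p\text{ is a prime dividing }n\rangle .
\]
\end{corollary}

\begin{proof}
The ring $\Lambda=\Z[1/n]$ is a principal ideal domain, so $M\cong\Lambda$. The $\Lambda$-module $H^2(Q,\Lambda)$ is finitely generated and is annihilated by $g-1$ for every $g\in Q$. It is therefore finite and equal to $H^2(Q,\wh\Lambda)$, and $\Lambda e\cong\Z/f$ with $f$ coprime to $n$.

By Theorem~\ref{Thm::Reduction} and Lemma~\ref{Lem::Basic}(3), the genus consists of the extensions of $Q$ by $\Lambda$ with class in $\wh\Lambda^\times e=(\Z/f)^\times e$. In each of them, $\Lambda$ is the centraliser of the commutator subgroup, and $\Aut(\Lambda,Q)$ is trivial. So two of them are isomorphic exactly when their classes differ by an element of $\Lambda^\times$.
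\end{proof}

\subsection{Wreath Products}
We use the theorem of Quillen, Suslin and Swan \cite{Swan}: finitely generated projective modules over a Laurent polynomial ring over $\Z$ or a field are free.

\thmB*

\begin{proof}[Proof of Theorem~\ref{Thm::Examples}]
Subrings of $\Q$ are principal ideal domains, and unique factorisation domains have trivial Picard group. So (1) and (2) follow from Theorem~\ref{Thm::Genus}.

For (3), we may assume that $F\ne0$. Let $Q=\Z^d$, $R=\Z Q$ and $M=F\otimes R$, so that $F\wr\Z^d=M\rtimes Q$. A prime minimal over $\Ann_R(M)$ is either $0$ or $pR$ for a prime number $p$, and so it is faithful. By Proposition~\ref{Prop::Transfer}, every group in the genus has the form $N\rtimes Q$, where $\wh N$ is a twist of $F\otimes\wh R$ by a ring automorphism of $\wh R$. Every such twist is isomorphic to $F\otimes\wh R$. Hence $\wh N\cong\wh M$, and we must show that $N\cong M$.

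Write $N[n]$ for the kernel of multiplication by $n$. By exactness, completion commutes with all the kernels, sums and quotients below. If $n$ is the exponent of the torsion subgroup of $F$, then $N/N[n]$ has a free completion. It is therefore projective, hence free, and splits off. Passing to $N[n]$ and then to its primary components, we reduce to the case $F=\bigoplus_j(\Z/p^j)^{m_j}$. For $j\ge1$, consider the $R/pR$-module
\[
U_j=\frac{N[p^j]}{N[p^{j-1}]+(pN\cap N[p^j])}.
\]
Comparison with $M$ shows that its completion is free of rank $m_j$. So $U_j$ is free of rank $m_j$ over $R/pR$. Lifting bases of the $U_j$ to $N[p^j]$ defines a homomorphism
\[
\psi\colon M=\bigoplus_j(R/p^jR)^{m_j}\longrightarrow N .
\]
The images of the $N[p^j]$ filter $N/pN$ with successive quotients $U_j$. Thus $\psi$ is surjective modulo $p$, and hence surjective, since a power of $p$ annihilates $N$. Finally, $\wh\psi\colon\wh M\to\wh N\cong\wh M$ is a surjective endomorphism of a finitely generated module over a commutative ring, so it is injective. Therefore $\psi$ is an isomorphism.
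\end{proof}

\subsection{Finite Presentability}
For an ideal $I\trianglelefteq\Z A$, let $\Sigma(I)$ be the set of non-zero homomorphisms $\chi\colon A\to\mathbb R$ for which $I$ contains an element $1-\lambda$ with $\chi>0$ on the support of $\lambda$. If $\Gamma$ is finitely generated metabelian and $I=\Ann_{\Z A}(\Gamma')$, then $\Sigma(I)$, taken up to positive scaling, is its Bieri--Strebel invariant \cite[Proposition 2.1]{BS}. By the main theorem of \cite{BS}, the group $\Gamma$ is finitely presented if and only if $\Sigma(I)\cup-\Sigma(I)$ contains every non-zero $\chi$.

\thmD*

\begin{proof}[Proof of Theorem~\ref{Thm::FP}]
Take $\alpha,I,J$ as in \eqref{Eq::Ann}, and let $\fp\mapsto\fq$ be the bijection of Theorem~\ref{Thm::Untwist}. For fixed $\chi$, the elements $1-\lambda$ above are closed under multiplication. Since $I$ contains a product of its minimal primes,
\[
\Sigma(I)=\bigcap_\fp\Sigma(\fp)\qquad\text{and likewise}\qquad\Sigma(J)=\bigcap_\fq\Sigma(\fq).
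\]
If a non-zero $\chi$ does not factor through $Q(\fp)$, then $\fp$ contains $1-a$ for some $a\in A$ with $\chi(a)>0$, so $\chi\in\Sigma(\fp)$. If it does factor, then Lemma~\ref{Lem::Core} shows that $\chi\in\Sigma(\fp)$ if and only if $1\in\Lambda(\fp)^\circ$ is an integer combination of elements of $Q(\fp)^\circ$ on which $\chi>0$. The same holds for $\fq$.

Consider linear maps $\beta\colon A\otimes\Q\to B\otimes\Q$ subject to the following condition. For every $\fp$, and every $a\in A$ whose image lies in $Q(\fp)^\circ$, the elements $\beta(a)$ and $\alpha(a)$ have the same image in $Q(\fq)\otimes\Q$. This makes sense because the image of $\alpha(a)$ in $\wh{Q(\fq)}$ lies in $Q(\fq)^\circ$. The condition is a finite system of inhomogeneous linear equations over $\Q$, and the $2$-adic component of $\alpha$ is an invertible solution over $\Q_2$. So the rational solutions form a non-empty affine space on which the determinant does not vanish identically. Choose an invertible rational solution $\beta$.

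The map $\beta$ sends the kernel of $A\otimes\Q\to Q(\fp)\otimes\Q$ into the kernel of $B\otimes\Q\to Q(\fq)\otimes\Q$, and onto it by a dimension count. On the cores it is induced by an isomorphism $\Lambda(\fp)^\circ\cong\Lambda(\fq)^\circ$. By the description above, $\chi\in\Sigma(\fq)$ if and only if $\chi\circ\beta\in\Sigma(\fp)$. Intersecting over the minimal primes shows that $\chi\mapsto\chi\circ\beta$ carries $\Sigma(J)$ onto $\Sigma(I)$.
\end{proof}

\subsection{Infinite Genus in Finite Rank}
Theorem~\ref{Thm::Untwist} controls only the reduced quotient of a ring. We finish by showing that nilpotent elements can produce an infinite genus.

\thmE*

\begin{proof}[Proof of Theorem~\ref{Thm::Infinite}]
Put $t=2(1+\varepsilon)$ and $u_j=1+2^j\varepsilon$. For $a,b\in\Z$, we have
\begin{equation}\label{Eq::Powers}
t^au_j^b=2^a\bigl(1+(a+2^jb)\varepsilon\bigr),
\end{equation}
so $Q_j\cong\Z^2$. The subring generated by $Q_j$ contains $t^{-j}(u_j-1)=\varepsilon$ and $t^{-1}(1+\varepsilon)=\frac12$, so it is $\Lambda$. The Picard group is unchanged on factoring out a nilpotent ideal, so $\Pic(\Lambda)=\Pic(\Z[\frac12])=0$.

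The group $\Gamma_j$ is an extension of $\Z^2$ by $\Z[\frac12]^2$. It is thus torsion-free and metabelian, of finite rank and Hirsch length four. Since $t\,\Z[\varepsilon]=2\Z[\varepsilon]$, it is an ascending HNN-extension of the polycyclic group $\Z[\varepsilon]\rtimes\langle u_j\rangle$, and so it is finitely presented.

We have $\wh{\Gamma_j}=\wh\Lambda\rtimes\wh{Q_j}$, where $\wh\Lambda=\prod_{p\ne2}\Z_p[\varepsilon]$. Let $\kappa\in\wh\Z^\times$ have component $1$ at the prime $2$ and component $2^j$ at every odd prime. Then $u_0^\kappa$ acts on $\wh\Lambda$ as multiplication by $1+\kappa\varepsilon=u_j$. Hence $t\mapsto t$ and $u_j\mapsto u_0^\kappa$ define an isomorphism $\wh{Q_j}\to\wh{Q_0}$ compatible with the actions, and $\wh{\Gamma_j}\cong\wh{\Gamma_0}$.

Finally, $t-1=1+2\varepsilon$ is a unit, so $\Gamma_j'=\Lambda$. The set of rational numbers $c$ such that some element of $\Gamma_j$ acts on $\Gamma_j'$ as multiplication by $c$ is an isomorphism invariant of $\Gamma_j$. By \eqref{Eq::Powers}, it is the cyclic group generated by $2^{2^j}$. This determines $j$.
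\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{Baumslag} G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem{BS} R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. \textbf{41} (1980), 439--464.

\bibitem{Blachar} G.~Blachar, \emph{Profinite rigidity of lamplighter groups}, arXiv:2410.15945.

\bibitem{Chevalley} C.~Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan \textbf{3} (1951), 36--44.

\bibitem{CS} C.~Corrales-Rodrig\'a\~nez and R.~Schoof, \emph{The support problem and its elliptic analogue}, J. Number Theory \textbf{64} (1997), 276--290.

\bibitem{DFPR} J.~D.~Dixon, E.~W.~Formanek, J.~C.~Poland and L.~Ribes, \emph{Profinite completions and isomorphic finite quotients}, J. Pure Appl. Algebra \textbf{23} (1982), 227--231.

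\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES \textbf{24} (1965).

\bibitem{GPS} F.~J.~Grunewald, P.~F.~Pickel and D.~Segal, \emph{Polycyclic groups with isomorphic finite quotients}, Ann. of Math. \textbf{111} (1980), 155--195.

\bibitem{Hall} P.~Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math. Soc. \textbf{9} (1959), 595--622.

\bibitem{Hanany} L.~Hanany, \emph{Regularity of profinite isomorphisms of hyperbolic 3-manifolds}, arXiv:2607.04530.

\bibitem{Lang} S.~Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{Lubotzky} A.~Lubotzky, \emph{Finiteness properties and profinite completions}, Bull. London Math. Soc. \textbf{46} (2014), 103--110.

\bibitem{Nery} G.~J.~Nery, \emph{Profinite genus of fundamental groups of torus bundles}, Comm. Algebra \textbf{48} (2020).

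\bibitem{NW} N.~Nikolov and J.~Wykowski, \emph{The profinite rigidity of torsion-free lamplighter groups}, arXiv:2512.19295.

\bibitem{Pickel} P.~F.~Pickel, \emph{Metabelian groups with the same finite quotients}, Bull. Austral. Math. Soc. \textbf{11} (1974), 115--120.

\bibitem{Rosenlicht} M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J. Math. \textbf{65} (1976), 485--492.

\bibitem{Schinzel} A.~Schinzel, \emph{Abelian binomials, power residues and exponential congruences}, Acta Arith. \textbf{32} (1977), 245--274.

\bibitem{Serre} J.-P.~Serre, \emph{Zeta and $L$ functions}, in Arithmetical Algebraic Geometry, Harper and Row, 1965, 82--92.

\bibitem{Suciu} A.~I.~Suciu, \emph{Profinite completions and cohomology jump loci}, arXiv:2609.38675.

\bibitem{Sun} C.-L.~Sun, \emph{Solutions of a linear equation in a subgroup of units in a function field}, arXiv:1101.3045.

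\bibitem{Swan} R.~G.~Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. \textbf{237} (1978), 111--120.

\bibitem{Ueki} J.~Ueki, \emph{The profinite completions of knot groups determine the Alexander polynomials}, Algebr. Geom. Topol. \textbf{18} (2018), 3013--3030.

\bibitem{Voloch} J.~F.~Voloch, \emph{The equation $ax+by=1$ in characteristic $p$}, J. Number Theory \textbf{73} (1998), 195--200.

\bibitem{Wyk} J.~Wykowski, \emph{Profinite rigidity over Noetherian domains}, arXiv:2502.10278.

\bibitem{FreeMetab} J.~Wykowski, \emph{The profinite rigidity of free metabelian groups}, preprint, 2025.

\end{thebibliography}

\end{document}
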